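\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}{Claim}[section]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ralg}{\R_{\mathrm{alg}}}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\FF}{\mathcal F}
\newcommand{\ov}{\overline}
\newcommand{\SC}{\mathrm{SC}_{\R}}
\DeclareMathOperator{\texp}{e}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Fin}{Fin}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Der}{Der}
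\DeclareMathOperator{\EDer}{EDer}
\newcommand{\Tres}{T^{dc}_{\texp}}
\newcommand{\Tglob}{T^{dc}_{\exp}}

\title[Axiomatization of the real exponential field]{A short proof of the axiomatization of the real exponential field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{03C10, 03C64, 12J10, 12L12}
\keywords{Real exponentiation, definable completeness, model completeness, Ax's theorem}

\begin{document}

\begin{abstract}
Berarducci and Gallinaro have shown that, if Schanuel's conjecture holds, then definable completeness and the equations $\exp'=\exp$, $\exp(0)=1$ axiomatize the real exponential field. We give a short proof which uses neither o-minimality nor the theorems of Wilkie and Ressayre. It shows, without any conjecture, that these axioms are model complete. The same argument covers the restricted exponential function, and in that case it also yields polynomial boundedness.
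\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

By the work of Tarski \cite{Tarski}, an ordered field is elementarily equivalent to $\R$ exactly when it is \emph{definably complete}, that is, when each non-empty definable subset which is bounded above has a supremum. Tarski also raised the decision problem for the theory $T_{\exp}$ of $\R_{\exp}=(\R,\exp)$. Wilkie \cite{Wilkie} showed that $T_{\exp}$ is model complete, and Macintyre and Wilkie \cite{MW} derived its decidability from the real case $\SC$ of Schanuel's conjecture. This is the assertion that $\Q(a_1,\dots,a_n,e^{a_1},\dots,e^{a_n})$ has transcendence degree at least $n$ whenever $a_1,\dots,a_n\in\R$ are linearly independent over $\Q$.\footnote{A proof of Schanuel's conjecture was announced by OpenAI in December 2026, as reported in \cite[Remark 1]{Lawton}. We have not examined it, and we keep $\SC$ as a hypothesis.}

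Berarducci and Gallinaro \cite{BG} recently obtained the exponential analogue of Tarski's axiomatization: under $\SC$, the theory $\Tglob$ of definably complete ordered fields with a solution of $\exp'=\exp$, $\exp(0)=1$ axiomatizes $T_{\exp}$. They first prove that the corresponding theory $\Tres$ of exponentiation on $(-1,1)$ is model complete. This step relies on the o-minimality theorem of Fornasiero--Servi and Hieronymi \cite{FS,Hieronymi}, on Servi's decomposition of Noetherian varieties \cite{Servi}, and on a uniform version of Ax's theorem \cite{Ax} applied to germs of definable functions. They then embed a prime model in every model of $\Tres$ (compare Krapp \cite{Krapp}), and pass to the unrestricted function by a theorem of Ressayre \cite{Ressayre}.

Here we give a shorter proof of their theorem (Theorem \ref{thm:complete}). Apart from basic model theory, semialgebraic geometry and elementary calculus, it quotes two classical results: Ax's theorem in its original form, and Kaplansky's embedding of real closed fields into power series fields. The restricted and the unrestricted function are treated by one argument. In particular we prove unconditionally that $\Tglob$, as well as $\Tres$, is model complete (Theorem \ref{thm:model-complete}), which contains Wilkie's theorem on $T_{\exp}$. We also find that $\Tres$ is polynomially bounded (Corollary \ref{cor:poly}), a problem left open in \cite{BG}.

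Given models $M\subseteq N$, we must show that a regular solution $z\in N^n$ of $n$ equations over $M$ lies in $M^n$. Two observations make the induction on $n$ short. The first is that its asymptotic part is algebraic. To a field $L$ between $M$ and $N$ we attach the usual predimension, and we show that it drops on passing to the residue field whenever $M$ is not cofinal in $L$ (Corollary \ref{cor:drop}). For this we split the valuation into steps of rank one, in each of which $\exp$ is given by its power series and Ax's theorem applies. This one inequality bounds $z$, and it also shows that the curve given by the first $n-1$ equations is closed and bounded over an interval around $z_1$. The second observation is that the signs of the last equation on the fibres of this curve define, inside $M$, the cut of $z_1$. The definable completeness of $M$ then concludes the induction.

Several ideas are borrowed. The reduction to regular solutions by means of a nearest point, and the counting of signs along a curve, come from \cite{Wilkie}, which builds on Khovanskii \cite{Khovanskii}. Proposition \ref{prop:valuation} is a form of Wilkie's valuation inequality, and its use for unbounded arguments of $\exp$ is also his. From \cite{BG} we take the overall plan, the idea of applying Ax's theorem in a residue field, and the lifting of regular solutions (Lemma \ref{lem:lift} is a variant of \cite[Lemma 13.1]{BG}). We relate the predimension to derivations as Kirby does in \cite{Kirby}, and Ax's theorem was applied to generalized power series in \cite{KMS}. The way in which $\SC$ enters is due to Macintyre and Wilkie \cite{MW}.

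\subsection{Organization of the paper}
Sections \ref{sec:prelim} and \ref{sec:exp} collect standard facts. In Section \ref{sec:lift} we define Khovanskii points and lift them from a residue field. Section \ref{sec:Ax} states the theorems of Ax and Kaplansky, from which we derive the inequality for the predimension in Section \ref{sec:predim}. The induction is carried out in Section \ref{sec:induction}. Model completeness follows in Section \ref{sec:mc}, and completeness in Section \ref{sec:complete}, the only place where $\SC$ is assumed. Section \ref{sec:poly} contains the application to polynomial boundedness.

\section{Semialgebraic preliminaries}\label{sec:prelim}

Let $F\subseteq K$ be real closed fields. By Tarski's theorem, a semialgebraic set or function over $F$ can be interpreted in $K$, where it keeps its first-order properties. We write $U(K)$ for the interpretation of a set $U$. Smooth means $C^\infty$, the Jacobian matrix of $f$ is denoted by $f'$, and $|w|$ is the euclidean norm. For $w\in K^m$, let $F\langle w\rangle$ be the relative algebraic closure of $F(w)$ in $K$. We call $w$ \emph{generic} over $F$ if its coordinates are algebraically independent over $F$, or equivalently if it lies in no semialgebraic set over $F$ of dimension less than $m$.

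We use the basic properties of semialgebraic dimension and the following facts, for which see \cite[Chapters 2 and 5]{BCR}.
\begin{itemize}
\item[(S1)] The elements of $F\langle w\rangle$ are the values at $w$ of the semialgebraic functions over $F$.
\item[(S2)] If $w$ is generic, a semialgebraic condition over $F$ which is true at $w$ holds on an open semialgebraic set over $F$ containing $w$. A semialgebraic function over $F$ defined at $w$ is smooth on such a set.
\item[(S3)] A semialgebraic set over $F$ of dimension $m$ is a finite union of images of smooth semialgebraic maps with domains $F^j$, $j\leq m$.
\end{itemize}

\begin{lem}\label{lem:chain}
Let $D$ be a derivation of $K$ vanishing on $F$, and let $f$ be a smooth semialgebraic function over $F$ on an open set containing $w\in K^m$. Then $D(f(w))=f'(w)\,Dw$.
\end{lem}

\begin{proof}
Suppose first that $w$ is generic. Take a polynomial $p(X,Y)$ over $F$ which vanishes at $(w,f(w))$ while $\partial p/\partial Y$ does not. By (S2), $p(X,f(X))=0$ near $w$. The formula follows by comparing the derivative of this identity with the result of applying $D$ to $p(w,f(w))=0$. In general, write $w=\phi(u)$ with $u$ generic and $\phi$ semialgebraic over $F$, and apply the first case to $\phi$ and to $f\circ\phi$.
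\end{proof}

\section{Definably complete exponential fields}\label{sec:exp}

A definably complete expansion of an ordered field is real closed, and elementary calculus holds for its definable functions \cite{Miller,Servi}. We need the following. Intervals are definably connected. A continuous definable map sends closed bounded definable sets to closed bounded sets. The mean value theorem, Taylor's formula with Lagrange remainder and the implicit function theorem hold in their usual form for smooth definable maps.

\begin{defn}
The theory $\Tglob$ describes the definably complete structures $(K,\exp)$, where $K$ is an ordered field, $\exp(0)=1$ and $\exp'=\exp$. The theory $\Tres$ describes the definably complete structures $(K,\texp)$, where $K$ is an ordered field, $\texp(0)=1$, $\texp'=\texp$ on $(-1,1)$, and $\texp=0$ elsewhere.
\end{defn}

From now on $T$ is either of these theories, and a \emph{model} is a model of $T$. We refer to $T=\Tres$ as the \emph{restricted case}.

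Let $K$ be a model and $f$ its distinguished function. On the interval where $f'=f$, the products $f(x)f(-x)$ and $f(x+y)f(-x)$ have derivative zero in $x$. Hence $f$ is positive there, and $f(x+y)=f(x)f(y)$ when $x$, $y$ and $x+y$ lie in that interval. In the restricted case we can therefore define $\exp$ on the convex hull $\Fin(K)$ of $\Q$, by $\exp(x)=\texp(x/k)^k$ for $|x|<k\in\N$.

In both cases $\exp$ is an increasing homomorphism with $\exp'=\exp$. Taylor's formula gives $\exp(x)\geq 1+x$, hence $\exp(1)=\exp(-1/2)^{-2}\leq4$, and then
\begin{equation}\label{eq:taylor}
\Bigl|\exp(x)-\sum_{i<k}\frac{x^i}{i!}\Bigr|\leq\frac{4|x|^k}{k!}\qquad(|x|\leq1,\ k\in\N).
\end{equation}
By the intermediate value theorem, the inverse function $\log$ is defined on $K^{>0}$ or, in the restricted case, on the union of the intervals $(1/k,k)$ with $k$ a positive integer. It is smooth with derivative $1/y$. It is definable (in the restricted case, on each of these intervals) by a formula independent of $K$. If $M\subseteq N$ are models, then $\exp$ and $\log$ on $N$ extend those on $M$.

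\section{Lifting Khovanskii points}\label{sec:lift}

\begin{defn}
A \emph{system} over a real closed field $F$ is a tuple $h=(h_1,\dots,h_n)$ of expressions
\[
h_i=\log y_i-x_i,
\]
where $x_i$ and $y_i>0$ are smooth semialgebraic functions on an open semialgebraic set $U\subseteq F^m$. In the restricted case we require that $1/k<y_i<k$ on $U$ for some positive integer $k$. An \emph{$n$-Khovanskii point} over $F$ is a zero $w$ of such a system, with $m=n$, at which $h'(w)$ is invertible.
\end{defn}

A system gives a smooth definable map $U(K)\to K^n$ in every model $K\supseteq F$. We prefer systems to the exponential polynomials of \cite{BG} because the matrix $h'$, whose rows are $y_i'/y_i-x_i'$, is semialgebraic over $F$.

Now let $N$ be a model, and let $F\subseteq N$ be either a submodel or the field $\Ralg$ of real algebraic numbers. The convex hull $\OO$ of $F$ in $N$ is a valuation ring. We denote its maximal ideal by $\mm$, its valuation by $v$, and its residue map by $x\mapsto\ov x$. The residue field $\ov N$ is a real closed extension of $F$.

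By the inequalities of Section \ref{sec:exp}, $\exp$ maps $\OO\cap\dom(\exp)$ onto $\OO^\times\cap\dom(\log)$, and $\mm$ onto $1+\mm$. Thus $\exp$ and $\log$ induce mutually inverse maps in $\ov N$, which commute with the residue map and which we denote by the same symbols. In particular $h$ and the semialgebraic matrix $h'$ can be evaluated in $\ov N$, and we may speak of Khovanskii points there.

\begin{lem}\label{lem:lift}
Let $h$ be a system of $n$ equations over $F$ on $U\subseteq F^n$. Let $p\in U(\ov N)$ be generic over $F$, with $h(p)=0$ and $h'(p)$ invertible. Then there is $w\in U(N)\cap\OO^n$ with $\ov w=p$, $h(w)=0$ and $h'(w)$ invertible.
\end{lem}

\begin{proof}
Let $w\in\OO^n$ be any lift of $p$. As $p$ is generic, $F[w]\cap\mm=0$. So $F\langle w\rangle\subseteq\OO$, and the residue map embeds this real closed field in $\ov N$ over $F$. By Tarski's theorem $w\in U(N)$, and $x_i(w)$, $y_i(w)$, $h'(w)$ have residues $x_i(p)$, $y_i(p)$, $h'(p)$. Hence $h(w)\in\mm^n$ and $h'(w)$ is invertible.

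Fix one lift $w_0$. We may assume that $r=|h(w_0)|^{1/2}\in\mm$ is not zero. The closed ball $B$ with centre $w_0$ and radius $r$ consists of lifts of $p$. For $w$ on its boundary, the mean value theorem applied to each $h_i$ gives
\[
\frac{h(w)}r=\frac{h(w_0)}r+J\,\frac{w-w_0}r
\]
for a matrix $J$ with residue $h'(p)$. The first summand has residue zero. The second does not, since $(w-w_0)/r$ is a unit vector. So $|h(w)|>|h(w_0)|$, and $|h|^2$ attains its minimum on $B$ at an interior point $w$. There $h'(w)^{\mathsf T}h(w)=0$, whence $h(w)=0$.
\end{proof}

\section{Ax's theorem and power series}\label{sec:Ax}

\begin{thm}[{\cite[Theorem 3]{Ax}}]\label{thm:ax}
Let $\Delta$ be a set of derivations of a field $H$ of characteristic zero, with common field of constants $C$. Let $a_1,\dots,a_s\in H$ be $\Q$-linearly independent modulo $C$, and let $b_1,\dots,b_s\in H^\times$ satisfy $Db_i=b_iDa_i$ for all $D\in\Delta$. Then $\td(C(a,b)/C)\geq s+\rk(Da_i)_{D,i}$.
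\end{thm}

\begin{cor}\label{cor:ax}
In this situation, let $L$ be a field with $C(a,b)\subseteq L\subseteq H$. If $\Delta$ consists of $r$ derivations whose restrictions to $L$ are linearly independent over $H$, then $\td(L/C)\geq s+r$.
\end{cor}

\begin{proof}
Let $\rho=\rk(Da_i)$. The $H$-linear combinations of $\Delta$ which kill every $a_i$ give a space of dimension $r-\rho$ of derivations $L\to H$ vanishing on $C(a,b)$. So $\td(L/C(a,b))\geq r-\rho$.
\end{proof}

\begin{thm}[\cite{Kaplansky}]\label{thm:kaplansky}
Let $K$ be a real closed field with a convex valuation ring and value group $\Gamma$. Any maximal subfield $R$ of the valuation ring maps isomorphically onto the residue field, and $K$ embeds over $R$, as a valued field, in the field $R((t^\Gamma))$ of series with well-ordered support.
\end{thm}

This is the usual consequence of the uniqueness of maximal immediate extensions in residue characteristic zero: a cross-section makes $K$ an immediate extension of $R(t^\Gamma)$.

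\begin{lem}\label{lem:rank-one}
Let $K$, $R$ and $\Gamma$ be as in Theorem \ref{thm:kaplansky}, with $0<\dim_\Q\Gamma<\infty$. Let $I$ be a $\Q$-subspace of the maximal ideal such that $\sum_i a^i/i!$ converges in the valued field $K$ for each $a\in I$. Then $\td(K/R)\geq\dim_\Q I+\dim_\Q\Gamma$.
\end{lem}

\begin{proof}
Regard $K$ as a subfield of $H=R((t^\Gamma))$. Choose $f_1,\dots,f_r\in K^\times$ whose values form a basis of $\Gamma$, and let $\lambda_1,\dots,\lambda_r\colon\Gamma\to\Q$ be the dual basis. The derivations
\[
D_j\Bigl(\sum c_\gamma t^\gamma\Bigr)=\sum\lambda_j(\gamma)\,c_\gamma t^\gamma\qquad(j=1,\dots,r)
\]
of $H$ have common field of constants $R$. Their restrictions to $K$ are linearly independent over $H$, because the residue of $(D_jf_i/f_i)_{i,j}$ is the identity matrix. They do not decrease the valuation, so they are continuous. Hence $D_jb=bD_ja$ for $a\in I$ and $b=\sum a^i/i!$. Since $I\cap R=0$, Corollary \ref{cor:ax} gives the result.
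\end{proof}

\section{The predimension}\label{sec:predim}

In this section and the next, $M\subseteq N$ are arbitrary models, and $\OO$, $\mm$, $v$, $\ov N$ refer to the convex hull of $M$. For $K=N$ or $K=\ov N$, let $\FF(K)$ be the set of real closed fields $L$ with $M\subseteq L\subseteq K$ and $\td(L/M)<\infty$. If $L\in\FF(N)$, the image $\ov L$ of $L\cap\OO$ belongs to $\FF(\ov N)$.

\begin{defn}
For $L\in\FF(K)$, let $A(L)$ be the $\Q$-vector space of those $a\in L\cap\dom(\exp)$ with $\exp(a)\in L$. The \emph{predimension} of $L$ is
\[
\delta(L)=\td(L/M)-\dim_\Q A(L)/A(M)\in\Z\cup\{-\infty\}.
\]
Let $\Der(L)$ be the $L$-vector space of derivations of $L$ vanishing on $M$. Each $a\in A(L)$ gives a linear form $\omega_a(D)=D(\exp a)/\exp a-Da$ on it. We write $\EDer(L)$ for the common kernel of these forms.
\end{defn}

\begin{lem}\label{lem:eder}
Let $L\in\FF(K)$.
\begin{enumerate}
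\item $\delta(L)\leq\dim\EDer(L)$.
\item Let $w\in L^m$ be a zero of a system $h$ over a real closed field $F\subseteq L$. If $D\in\EDer(L)$ vanishes on $F$, then $h'(w)Dw=0$.
\item If $\EDer(L)=0$, then any transcendence basis $w$ of $L$ over $M$ is a Khovanskii point over $M$.
\end{enumerate}
\end{lem}

\begin{proof}
The space $\Der(L)$ has dimension $q=\td(L/M)$, and $a\mapsto\omega_a$ is $\Q$-linear and vanishes on $A(M)$. This gives (1). In (2), the element $a_i=x_i(w)$ lies in $A(L)$, as $\exp(a_i)=y_i(w)$, and Lemma \ref{lem:chain} yields
\begin{equation}\label{eq:omega}
\omega_{a_i}(D)=h_i'(w)Dw
\end{equation}
for every $D\in\Der(L)$ vanishing on $F$. For (3), choose $a_1,\dots,a_q\in A(L)$ such that the forms $\omega_{a_i}$ are linearly independent. By (S1) and (S2) there is a system $h$ over $M$ with $x_i(w)=a_i$ and $y_i(w)=\exp(a_i)$. Then $h(w)=0$, and the rows of $h'(w)$ are independent by \eqref{eq:omega}.
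\end{proof}

\begin{prop}\label{prop:valuation}
For $L\in\FF(N)$ we have
\[
\td(L/M)\geq\td(\ov L/M)+\dim_\Q(A(L)\cap\mm)+\dim_\Q v(L^\times).
\]
\end{prop}

\begin{proof}
Elements with $\Q$-independent values are algebraically independent over $M$, so $v(L^\times)$ has finite dimension. The convex subrings of $L$ containing $M$ therefore form a finite chain
\[
L\cap\OO=\OO_0\subsetneq\OO_1\subsetneq\dots\subsetneq\OO_p=L,
\]
with maximal ideals $L\cap\mm=\mm_0\supsetneq\dots\supsetneq\mm_p=0$. The fields $L_j=\OO_j/\mm_j$ are real closed extensions of $M$, with $L_0=\ov L$ and $L_p=L$. For $j\geq1$, the convex valuation ring $\OO_{j-1}/\mm_j$ of $L_j$ has residue field $L_{j-1}$ and an archimedean value group $\Gamma_j=\OO_j^\times/\OO_{j-1}^\times$.

Let $I_j\cong(A(L)\cap\mm_{j-1})/(A(L)\cap\mm_j)$ be the image of $A(L)\cap\mm_{j-1}$ in $L_j$. Suppose that $\alpha\in I_j$ is the image of $a\in A(L)\cap\mm_{j-1}$. The inequalities \eqref{eq:taylor} for $a$ pass to $L_j$, and $\alpha^k\to0$ because $\Gamma_j$ is archimedean. So $\sum\alpha^i/i!$ converges in $L_j$ to the image of $\exp(a)$. Lemma \ref{lem:rank-one}, with $R$ chosen to contain $M$, now gives
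\[
\td(L_j/M)-\td(L_{j-1}/M)\geq\dim_\Q I_j+\dim_\Q\Gamma_j.
\]
Summing over $j$ proves the proposition.
\end{proof}

\begin{cor}\label{cor:drop}
If $L\in\FF(N)$ and $L\not\subseteq\OO$, then $\td(\ov L/M)<\td(L/M)$ and $\delta(L)\geq\delta(\ov L)+1$.
\end{cor}

\begin{proof}
The first assertion follows from Proposition \ref{prop:valuation}, since $\Gamma=v(L^\times)\neq0$. The map $a\mapsto v(\exp a)$ from $A(L)$ to $\Gamma$ has kernel $A(L)\cap\OO$; call its image $\Gamma'$. The residue map sends $A(L)\cap\OO$ into $A(\ov L)$, with kernel $A(L)\cap\mm$, and is the identity on $A(M)$. Hence
\[
\dim_\Q A(L)/A(M)\leq\dim_\Q\Gamma'+\dim_\Q(A(L)\cap\mm)+\dim_\Q A(\ov L)/A(M).
\]
Together with Proposition \ref{prop:valuation} this gives
\begin{equation}\label{eq:drop}
\delta(L)\geq\delta(\ov L)+\dim_\Q\Gamma/\Gamma'.
\end{equation}

It remains to exclude $\Gamma'=\Gamma$. In that case, starting from $a_0\in L$ with $a_0>M$, we could choose $a_1,a_2,\ldots\in A(L)$ with $v(\exp a_{i+1})=v(a_i)$. Inductively $a_i>M$. Since $\exp(a)\geq(a/2)^2$ for $a>0$, we get $v(a_i)\leq2v(a_{i+1})<v(a_{i+1})<0$. So $a_1,a_2,\ldots$ are $\Q$-linearly independent modulo $\OO$. This is impossible, because $A(L)/(A(L)\cap\OO)\cong\Gamma'$ has finite dimension.
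\end{proof}

\section{Khovanskii points lie in the small model}\label{sec:induction}

We prove the following statement by induction on $n$.
\begin{itemize}
\item[$P_n$:] For all models $M\subseteq N$ and all $m\leq n$, every $m$-Khovanskii point over $M$ in $N^m$ belongs to $M^m$.
\end{itemize}

\begin{lem}\label{lem:residue}
Assume $P_{n-1}$. If $L\in\FF(\ov N)$ and $0<\td(L/M)<n$, then $\delta(L)\geq1$.
\end{lem}

\begin{proof}
Let $L$ be a counterexample of least transcendence degree. If $\EDer(L)=0$, a transcendence basis of $L$ over $M$ is a Khovanskii point by Lemma \ref{lem:eder}(3). By Lemma \ref{lem:lift} it is the residue of a Khovanskii point in $N$, whose coordinates are in $M$ by $P_{n-1}$. This is absurd.

So there is a non-zero $D\in\EDer(L)$. Its field of constants $C$ is a proper, relatively algebraically closed subfield of $L$, and $A(C)=A(L)\cap C$. By Corollary \ref{cor:ax}, $\td(L/C)\geq\dim_\Q A(L)/A(C)+1$. Hence $\delta(C)\leq\delta(L)-1<0$. In particular $C\neq M$, and $C$ is a smaller counterexample.
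\end{proof}

\begin{cor}\label{cor:unbounded}
Assume $P_{n-1}$. Let $w\in N^n$ and suppose that $L=M\langle w\rangle\not\subseteq\OO$. Then $\dim\EDer(L)\geq1$. If moreover $\ov L\neq M$, then $\dim\EDer(L)\geq2$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:eder}(1) and Corollary \ref{cor:drop}, $\dim\EDer(L)\geq\delta(\ov L)+1$ and $\td(\ov L/M)<n$. Now use $\delta(M)=0$ and Lemma \ref{lem:residue}.
\end{proof}

\begin{prop}\label{prop:induction}
$P_n$ holds for every $n\in\N$.
\end{prop}

\begin{proof}
The statement $P_0$ is trivial. Assume $P_{n-1}$, and let $z\in U(N)\subseteq N^n$ be a zero of a system $h$ over $M$ with $h'(z)$ invertible. After permuting the variables, the minor $J=\det\partial(h_1,\dots,h_{n-1})/\partial(w_2,\dots,w_n)$ does not vanish at $z$ (for $n=1$ we put $J=1$). Changing the sign of $h_n$ if necessary and shrinking $U$, we may assume that $J\neq0$ and $\sigma=(-1)^{n+1}\det(h')/J>0$ on $U$; these conditions are open and semialgebraic over $M$. Let
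\[
W=\{w\in U(N): h_1(w)=\dots=h_{n-1}(w)=0\},\qquad W_s=\{w\in W:w_1=s\}.
\]
By the implicit function theorem, $W$ is locally the graph of a smooth function of $w_1$. By Cramer's rule the derivative of $h_n$ along such a graph is $\sigma$, so $h_n$ is strictly increasing along it.

With their first coordinate removed, the points of $W_s$ are $(n-1)$-Khovanskii points over $N$, and over $M$ if $s\in M$. So $P_{n-1}$ gives
\begin{equation}\label{eq:fibres}
W_s\subseteq M^n\quad\text{for }s\in M.
\end{equation}
It also shows that, for any $s\in N$, the set $W_s$ acquires no new points in elementary extensions of $N$. By compactness each $W_s$ is finite.

By \eqref{eq:fibres} it is enough to prove that $z_1\in M$. Suppose not. Lemma \ref{lem:eder}(2) shows that $\EDer(M\langle z\rangle)=0$, so $M\langle z\rangle\subseteq\OO$ by Corollary \ref{cor:unbounded}. The residue map is injective on this field, and therefore
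\begin{equation}\label{eq:cut}
z_1\in\OO\quad\text{and}\quad\ov{z_1}\notin M.
\end{equation}

\begin{claim}
There are $a,b\in M$ with $a<z_1<b$ such that $X=\{w\in W:a\leq w_1\leq b\}$ is closed and bounded in $N^n$.
\end{claim}

\begin{proof}[Proof of the claim]
For $w\in U(N)$ let $\rho(w)=|w|+1/\dist(w,N^n\setminus U(N))$, omitting the second term if $U(N)=N^n$. This function is semialgebraic over $M$, and its sublevel sets are closed and bounded in $N^n$. As $W$ is closed in $U(N)$, it suffices to find $a,b$ such that $\rho$ is bounded on $X$.

If there are none, compactness gives a point $w$ of $W$ in an elementary extension $N'$ of $N$ such that $\rho(w)>M$, and $a\leq w_1\leq b$ whenever $a,b\in M$ and $a<z_1<b$. Let $L=M\langle w\rangle$. By \eqref{eq:cut} such intervals $[a,b]$ exist, and each element of $M$ lies outside one of them. Thus $w_1$ has a residue, which is not in $M$. Since $\rho(w)\in L$, Corollary \ref{cor:unbounded} for the pair $M\subseteq N'$ gives $\dim\EDer(L)\geq2$. Hence some non-zero $D\in\EDer(L)$ has $Dw_1=0$. But $J(w)\neq0$, so Lemma \ref{lem:eder}(2) applied to $(h_1,\dots,h_{n-1})$ forces $Dw=0$. Then $D=0$, a contradiction.
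\end{proof}

\begin{claim}
The set $\{s\in M:a\leq s<z_1\}$ is definable in $M$.
\end{claim}

\begin{proof}[Proof of the claim]
We work first in $N$. Let $s_0\in[a,b]$, and let $k$ be the number of points of $W_{s_0}$. Surround them by disjoint open boxes in each of which $W$ is a graph. The part of $X$ outside the boxes is closed and bounded, so its projection to the first coordinate is closed, and it omits $s_0$. Over a neighbourhood of $s_0$ in $[a,b]$, the set $X$ thus consists of exactly these $k$ graphs. As $[a,b]$ is definably connected, $k$ does not depend on $s_0$.

For $s\in[a,b]$, let $g_1(s)\leq\dots\leq g_k(s)$ be the values of $h_n$ on $W_s$, listed with multiplicity. Locally, the definable function $g_j$ is the $j$-th smallest of $k$ strictly increasing functions, so it is locally strictly increasing. By definable completeness it is strictly increasing on $[a,b]$. Choose $j$ with $g_j(z_1)=h_n(z)=0$. For $s\in[a,b]$ we obtain
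\[
s<z_1\iff g_j(s)<0\iff h_n\text{ is negative at $j$ or more points of }W_s.
\]
When $s\in M$, the last condition can be evaluated in $M$, by \eqref{eq:fibres}.
\end{proof}

Since $M$ is definably complete, this set has a supremum $c$ in $M$. Then $|z_1-c|\leq\varepsilon$ for every positive $\varepsilon\in M$. So $\ov{z_1}=c$, contrary to \eqref{eq:cut}.
\end{proof}

\section{Model completeness}\label{sec:mc}

The next lemma reduces existential sentences to Khovanskii points. It serves for completeness as well.

\begin{lem}\label{lem:witness}
Let $F$ be a real closed subfield of a model $N$, and let $\varphi$ be an existential sentence with parameters in $F$ which is true in $N$. Then there is a system $h$ over $F$, defined on the whole of some $F^m$, such that:
\begin{enumerate}
\item if $h$ has a zero $u$ in a model $K\supseteq F$, then $\varphi$ is true in $K$, with witnesses in $F\langle u\rangle$;
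\item $h$ has a zero $w\in N^m$ which is generic over $F$ and satisfies $\rk h'(w)=m$.
\end{enumerate}
\end{lem}

\begin{proof}
Introduce new variables $x_i,y_i$ ($i=1,\dots,n$) for the argument and the value of each occurrence of the exponential in $\varphi$. The relation between them reads $y_i>0\wedge x_i=\log y_i$. In the restricted case it is instead the disjunction of $|x_i|<1\wedge1/4<y_i<4\wedge x_i=\log y_i$ and the semialgebraic condition $|x_i|\geq1\wedge y_i=0$. We then keep the alternative satisfied by some fixed witnesses in $N$, and list only the pairs of the first kind. Eliminate all other variables by Tarski's theorem. We obtain a semialgebraic set $S\subseteq F^{2n}$ such that $S(N)$ contains a point with $x=\log y$, and any such point in a model $K\supseteq F$ provides witnesses for $\varphi$ in $F\langle x,y\rangle$.

Replace $S$ by a semialgebraic subset over $F$, of least possible dimension $m$, which still contains such a point in $N$. By (S3) we may assume that $S$ is the image of a smooth semialgebraic map $(x,y)\colon F^m\to F^{2n}$. Then $h=\log y-x$ satisfies (1). Its zero set $Z\subseteq N^m$ is closed and non-empty, and every point of $Z$ is generic over $F$ by the minimality of $m$. If $m=0$ we are done.

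Otherwise consider the semialgebraic set
\[
Y=\{(w,c)\in F^{2m}:\rk h'(w)<m\ \text{ and }\ w-c\perp\ker h'(w)\}.
\]
Its fibre over each $w$ has dimension less than $m$, so $\dim Y<2m$. Hence there is $c\in F^m$ such that $Y_c=\{w:(w,c)\in Y\}$ has dimension less than $m$. Let $w$ be a point of $Z$ nearest to $c$. By (S2), $h'$ has constant rank $r$ near $w$. Choose $r$ components of $h$ with independent differentials at $w$. Near $w$, their zero set is a smooth graph over a box in $N^{m-r}$, with tangent space $\ker h'(w)$ at $w$. The other components have derivative zero along this graph and vanish at $w$, so the graph lies in $Z$. The choice of $w$ now gives $w-c\perp\ker h'(w)$. Since $w$ is generic, $w\notin Y_c(N)$, and therefore $r=m$.
\end{proof}

\begin{thm}\label{thm:model-complete}
The theories $\Tglob$ and $\Tres$ are model complete.
\end{thm}

\begin{proof}
By Robinson's test \cite[Theorem 8.3.1]{Hodges}, it suffices to show that, for models $M\subseteq N$, an existential sentence $\varphi$ over $M$ which is true in $N$ is true in $M$. Take $h$ and $w$ from Lemma \ref{lem:witness}, with $F=M$. Some $m$ components of $h$ exhibit $w$ as a Khovanskii point over $M$. By Proposition \ref{prop:induction} we have $w\in M^m$, so $M\models\varphi$.
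\end{proof}

\section{Completeness}\label{sec:complete}

\begin{thm}\label{thm:complete}
If $\SC$ holds, then $\Tglob$ and $\Tres$ are complete. In particular $\Tglob$ axiomatizes $T_{\exp}$.
\end{thm}

\begin{proof}
The real field with its (restricted) exponential is a model. Let $\varphi$ be a sentence true in it. We must prove $\varphi$ in an arbitrary model $N$, which we may take to be $\aleph_0$-saturated. By Theorem \ref{thm:model-complete} we may assume that $\varphi$ is existential. Apply Lemma \ref{lem:witness} to $\Ralg\subseteq\R$, obtaining $h=(h_1,\dots,h_n)$ and a generic zero $w\in\R^m$. Order the components so that $g=(h_1,\dots,h_m)$ has invertible Jacobian matrix at $w$. Put $a_i=x_i(w)$, so that $e^{a_i}=y_i(w)$.

Suppose that $\sum k_ia_i=0$ with $k_i\in\Z$. The equations $\sum k_ix_i=0$ and $\prod y_i^{k_i}=1$ hold at $w$, hence by (S2) on an open semialgebraic neighbourhood of $w$ over $\Ralg$. On this set $\sum k_ih_i=0$ in every model.

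As $g'(w)$ is invertible, it follows that $a_1,\dots,a_m$ are linearly independent over $\Q$. All the $a_i$ and $e^{a_i}$ lie in $\Ralg\langle w\rangle$, which has transcendence degree $m$. So $\SC$ implies that each $a_j$ is a rational combination of $a_1,\dots,a_m$. By the previous paragraph there is an open semialgebraic neighbourhood $U$ of $w$ over $\Ralg$ such that each $h_j$ is a rational combination of $h_1,\dots,h_m$ on $U(N)$.

By saturation, the convex hull of $\Ralg$ in $N$ has residue field $\R$, and by \eqref{eq:taylor} the induced exponential is the usual one. Lemma \ref{lem:lift} lifts $w$ to a zero of $g$ in $U(N)$. This is a zero of $h$, so $N\models\varphi$.
\end{proof}

Since the axioms of $\Tglob$ form a recursive set, the theorem of Macintyre and Wilkie follows: $\SC$ implies that $T_{\exp}$ is decidable.

\section{Polynomial boundedness}\label{sec:poly}

We end with an unconditional consequence of \eqref{eq:drop}.

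\begin{cor}\label{cor:poly}
Let $M\models\Tres$ and let $f\colon M\to M$ be definable. Then there is $k\in\N$ such that $|f(s)|<s^k$ for all sufficiently large $s\in M$.
\end{cor}

\begin{proof}
By compactness it suffices, given $N\succeq M$ and $s\in N$ with $s>M$, to find $k\in\N$ with $|f(s)|<s^k$. By Theorem \ref{thm:model-complete}, the graph of $f$ is defined by an existential formula $\theta$ over $M$. Apply Lemma \ref{lem:witness} to $\exists u\,\theta(s,u)$, with $F=M\langle s\rangle$, and let $L=F\langle w\rangle$. Then $f(s)\in L$. By Lemma \ref{lem:eder}(2), any $D\in\EDer(L)$ with $Ds=0$ is zero, so $\delta(L)\leq\dim\EDer(L)\leq1$. In \eqref{eq:drop} we have $\Gamma'=0$, since we are in the restricted case, and $\delta(\ov L)\geq0$ by Lemma \ref{lem:residue} and Proposition \ref{prop:induction}. Hence $v(L^\times)=\Q\,v(s)$, and every element of $L$ is bounded by a power of $s$.
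\end{proof}

\end{document}
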